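\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newcommand{\D}{\mathbb D}
\newcommand{\Q}{\mathbb Q}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\dv}{{\rm div}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\db}{\overline\partial}

\begin{document}

\title{K\"ahler families with bounded scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

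\begin{abstract}
We show that the scalar curvature of a non-collapsed compact K\"ahler manifold controls its Ricci curvature in $L^p$, for every finite $p$, as soon as a Ricci potential is bounded. The constants do not depend on the complex structure. Together with the Green's function estimates of Guedj and T\^o, this extends the Donaldson--Sun convergence theorem to constant scalar curvature K\"ahler metrics in $\Q$-Gorenstein families with $L^p$-bounded volume densities: every Gromov--Hausdorff limit is homeomorphic to the singular fiber.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $(X,\omega)$ be a compact K\"ahler manifold of complex dimension $n\geq 2$, with scalar curvature $S$. If $\theta$ is a closed $(1,1)$-form cohomologous to the Ricci form, we can write
\begin{equation}\label{eq:F}
\Ric(\omega)=\theta-dd^cF, \qquad\text{hence}\qquad \Delta_\omega F=\tr_\omega\theta-S .
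\end{equation}
We call $F$ a Ricci potential. Passing from $S$ to $\Ric(\omega)$ is thus a Calder\'on--Zygmund problem for the Laplacian of a metric on which little is known.

\smallskip

Guo--Phong--Song--Sturm \cite{GPSS24} discovered that the volume form of a K\"ahler metric controls its Green's function. Guedj--T\^o \cite{GT24} made these estimates uniform in degenerating families. They deduced that constant scalar curvature K\"ahler (cscK) metrics on suitable smoothings have bounded diameter and are pre-compact in the Gromov--Hausdorff topology. This leaves open what the limit spaces are.

For K\"ahler--Einstein metrics the answer is given by Donaldson--Sun \cite{DS14}: the limit is the algebraic limit. The theory has been extended to lower Ricci bounds \cite{LS22,GSS26a,GSS26b} and to $L^p$ Ricci bounds with $p>n$ \cite{TZ16}. The results known to us under a scalar curvature bound require in addition
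\begin{itemize}
\item either a fixed complex manifold \cite{CC21};
\item or an $L^n$ bound on the full curvature tensor \cite{TV05,CWe11};
\item or a gluing construction at orbifold points \cite{BR15};
\item or that the metric be a positive time slice of a Ricci flow \cite{Bam18,CW20}.
\end{itemize}

Our main estimate needs none of these.

\begin{thmA}
Fix $\Lambda\geq1$ and $1\le p<\infty$. Assume that \eqref{eq:F} holds with
\begin{enumerate}
\item[(i)] $|S|\leq\Lambda$;
\item[(ii)] $|\theta|_\omega\leq\Lambda$ and $|F|\leq\Lambda$;
\item[(iii)] ${\rm diam}(X,\omega)\leq\Lambda$ and $\Vol(X,\omega)\geq\Lambda^{-1}$.
\end{enumerate}
Then for all $x\in X$ and $0<r\leq1$,
\begin{enumerate}
\item $|\nabla F|\leq C=C(n,\Lambda)$;
\item $C^{-1}r^{2n}\leq\Vol\, B_\omega(x,r)\leq Cr^{2n}$;
\item $\int_X|\Ric(\omega)|^p\,\omega^n\leq C_p=C_p(n,\Lambda)$.
\end{enumerate}
\end{thmA}

Assumption (ii) cannot be dropped. The cscK metrics of Arezzo--Pacard \cite{AP06} on blow-ups satisfy (i) and (iii), but they develop a bubble which is not Ricci-flat, so (3) fails for $p>n$.

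\medskip

Green's functions are what makes (ii) available in families. Let $\cX$ be a normal complex space with $K_\cX$ $\Q$-Cartier, and let $\beta$ be a K\"ahler form on $\cX$. Let $\pi:\cX\to2\D$ be a proper surjective holomorphic map with connected $n$-dimensional fibers $X_t$. We assume that $X_t$ is smooth for $t\neq0$ and that $X_0$ is reduced and normal. Fix $p_0>1$ and $B>0$. For $t\in\D^*$, let $\cK_t$ be the set of K\"ahler forms $\omega$ on $X_t$, cohomologous to $\beta_t=\beta_{|X_t}$, such that
$$
\int_{X_t}\left(\frac{\omega^n}{\beta_t^n}\right)^{p_0}\beta_t^n\leq B
\qquad\text{and}\qquad |S(\omega)|\leq B .
$$

\begin{thmB}
There exists $\Lambda=\Lambda(\cX,\beta,p_0,B)$ such that, for all $t\in\D^*$, every $\omega\in\cK_t$ satisfies $\beta_t\leq\Lambda\omega$ and the assumptions of Theorem A.
\end{thmB}

This identifies the limit spaces.

\begin{thmC}
Let $t_k\to0$ and $\omega_k\in\cK_{t_k}$. After passing to a subsequence:
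\begin{enumerate}
\item $\omega_k$ converges in $C^1_{\rm loc}(X_0^{\rm reg})$ to a K\"ahler metric $\omega_0=\beta_0+dd^c\f_0$, with $\f_0$ continuous on $X_0$. If the $\omega_k$ are cscK, the convergence is smooth and $\omega_0$ is cscK.
\item $(X_{t_k},\omega_k)$ converges in the Gromov--Hausdorff sense to the metric completion $Z$ of $(X_0^{\rm reg},\omega_0)$, and the identity of $X_0^{\rm reg}$ extends to a homeomorphism $Z\to X_0$.
\item The tangent cones of $Z$ are metric cones with Ricci-flat K\"ahler regular part. They are Euclidean exactly at the points of $X_0^{\rm reg}$, and $Z\setminus X_0^{\rm reg}$ has Hausdorff dimension at most $2n-4$.
\end{enumerate}
\end{thmC}

There is no restriction on the dimension or on the singular locus, and no polarization is needed. Theorem C applies to the smoothable cscK metrics of Pan--T\^o--Trusiani \cite{PTT23}, for which \cite[Corollary 3.2]{GT24} gives the diameter bound (see Corollary \ref{cor:csck}). We do not know whether the Ricci curvature of these metrics is bounded pointwise.

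\smallskip

Theorem A is proved in two steps. In Section \ref{sec:kato} we show that the Ricci curvature satisfies a strong Kato bound, which gives (1) and (2). In Section \ref{sec:CZ} we prove a Calder\'on--Zygmund inequality for $dd^c$ on non-collapsed K\"ahler manifolds with small Ricci curvature in $L^p$. We then apply it to $F$ at the largest scale where this smallness holds, and find that this scale is bounded from below. Theorems B and C are proved in Section \ref{sec:appl}.

Several ideas are borrowed. The weight $e^{F/2}$ in Lemma \ref{lem:bochner} and the integrations by parts in Section \ref{sec:fam} come from Chen--Cheng \cite{CC21}; see also \cite{PT24} for the singular setting. Lemma \ref{lem:cone} is an integrated form of a lemma of Cheeger--Tian \cite{CT94}, used by Hein--Sun \cite{HS17} and Chiu \cite{Chi24} to study subquadratic harmonic functions. The counting of non-conical scales is that of Cheeger--Naber \cite{CN13}. The peak functions of Section \ref{sec:GH} follow \cite{DS14}.

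\section{Ricci potentials and the Kato condition}\label{sec:kato}

We set $m=2n$, $dd^c=i\partial\db$ with $d^c=\frac i2(\db-\partial)$, and $\Delta=\tr_\omega dd^c$. The Laplace--Beltrami operator is $2\Delta$. We let $P_s=e^{2s\Delta}$ be the heat semigroup and $H_s$ its kernel. Unless stated otherwise, integrals are taken with respect to the Riemannian volume. For a real $(1,1)$-form $\eta$ and a real $2$-form $\eta'$,
\begin{equation}\label{eq:HR}
n(n-1)\,\eta\wedge\eta'\wedge\omega^{n-2}
=\big(\langle\eta,\omega\rangle\langle\eta',\omega\rangle-\langle\eta,\eta'\rangle\big)\,\omega^n .
\end{equation}

\subsection{Weak Ricci curvature bounds}

We first state the Riemannian results that we use. Set
$$
k_s=\sup_{x\in X}\int_0^sP_\tau|\Ric|(x)\,d\tau .
$$

\begin{theorem}[{\cite[\S3]{Car19}, \cite[\S2]{CMT24}}]\label{thm:kato}
Assume that $k_T\leq\frac1{16m}$.
\begin{enumerate}
\item For $0<s\leq T$, the function $H=H_s(x,\cdot)$ satisfies
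$$
e^{-2}\frac{|\nabla H|^2}{H}-\partial_sH\leq\frac{e^2m}{2s}H .
$$
\item If moreover $\int_0^T\sqrt{k_s}\,\frac{ds}s\leq A$, then for $0<r\leq R\leq\sqrt T$,
$$
\Vol\, B(x,R)\leq C(m,A)\,(R/r)^m\,\Vol\, B(x,r).
$$
\end{enumerate}
\end{theorem}

Fix $p>m$ and $\kappa>0$. We let $\cM$ denote the class of compact K\"ahler manifolds of dimension $n$ such that
$$
\int_X|\Ric|^p\leq\e_0
\quad\text{and}\quad
\kappa r^m\leq\Vol\, B(x,r)\leq\kappa^{-1}r^m\ \text{ for all }x\in X,\ r\leq1 .
$$
Replacing $\omega$ by $r^{-2}\omega$ multiplies $\int|\Ric|^p$ by $r^{2p-m}$. Thus $\cM$ is stable under these rescalings when $r\leq1$.

\begin{theorem}\label{thm:Lp}
The following hold in $\cM$ if $\e_0=\e_0(n,p,\kappa)$ is small enough.
\begin{enumerate}
\item {\rm\cite{DWZ18}} The Sobolev inequality $\|v\|_{2m/(m-2)}\leq C(\|\nabla v\|_2+\|v\|_2)$ holds with a uniform constant.
\item {\rm\cite{PW97}} For a uniform $C$, the bounded function
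$$
\Theta(x,r)=\big(r^{-m}\Vol\, B(x,r)\big)^{1/2p}-Cr^{1-m/2p}
$$
is non-increasing in $r\in(0,1]$.
\item {\rm\cite[\S2]{TZ16}} Any pointed sequence subconverges in the Gromov--Hausdorff sense to a space $(Z,o)$, and the volume measures converge to ${\mathcal H}^m$. Tangent cones of $Z$ are metric cones. The set $\cR$ of points with Euclidean tangent cone is an open connected K\"ahler manifold, on which the metrics and complex structures converge in $C^1_{\rm loc}$. The space $Z$ is the completion of $\cR$, and $Z\setminus\cR$ has Hausdorff dimension at most $m-4$.
\item If $\int|\Ric|^p\to0$ along the sequence, then $\cR$ is smooth and Ricci-flat, and $Z$ is an ${\rm RCD}(0,m)$ space {\rm\cite{Ket21}}. If moreover $r^{-m}{\mathcal H}^m(B(o,r))$ is constant, then $Z$ is a metric cone with vertex $o$ {\rm\cite{DPG16}}.
\end{enumerate}
\end{theorem}

We refer to the cones in (4) as \emph{model cones}.

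\subsection{A Bochner formula}

\begin{lem}\label{lem:bochner}
Assume that \eqref{eq:F} holds with $|F|\leq\Lambda$, and let $w\geq1$ be a function such that $|\theta|_\omega+|S|\leq w$. Set
$$
Q=e^{F/2}|\partial F|^2,\qquad D^2=\big|F_{jk}+\tfrac12F_jF_k\big|^2+|F_{j\bar k}|^2,
$$
where indices denote covariant derivatives. There are a smooth vector field $V$ and a constant $C=C(n,\Lambda)$ such that $|\nabla Q|\leq CD\sqrt Q$, $|V|\leq Cw\sqrt Q$ and
\begin{equation}\label{eq:bochner}
\Delta Q\geq C^{-1}D^2-Cw(w+Q)+\dv\, V .
\end{equation}
\end{lem}

\begin{proof}
In a unitary frame,
$$
Q_k=e^{F/2}\big[(F_{jk}+\tfrac12F_jF_k)F_{\bar j}+F_jF_{k\bar j}\big],
$$
which gives the first estimate. Bochner's formula and \eqref{eq:F} yield
$$
\Delta|\partial F|^2=|F_{jk}|^2+|F_{j\bar k}|^2+(\theta_{j\bar k}-F_{j\bar k})F_{\bar j}F_k+\langle\nabla\Delta F,\nabla F\rangle .
$$
When we multiply by $e^{F/2}$, the cross term in the Laplacian of the product is $e^{F/2}$ times ${\rm Re}(F_{jk}F_{\bar j}F_{\bar k})+F_{j\bar k}F_{\bar j}F_k$. Therefore
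$$
e^{-F/2}\Delta Q=D^2+\theta_{j\bar k}F_{\bar j}F_k+\tfrac12|\partial F|^2\Delta F+\langle\nabla\Delta F,\nabla F\rangle .
$$
We conclude by taking $V=e^{F/2}(\Delta F)\nabla F$, since $|\Delta F|\leq Cw$.
\end{proof}

\subsection{Non-collapsing}

\begin{prop}\label{pro:kato}
Under assumptions {\rm(i)} and {\rm(ii)} of Theorem A, there is $C=C(n,\Lambda)$ such that $|\nabla F|\leq C$ and $k_s\leq C\sqrt s$ for $s\leq C^{-1}$. If {\rm(iii)} also holds, then so does conclusion {\rm(2)}, and $\Vol(X)\leq C$.
\end{prop}

\begin{proof}
Let $T$ be the largest number in $(0,1]$ such that $k_T\leq\frac1{16m}$. Integrating Theorem \ref{thm:kato}.1 over $X$ and using Cauchy--Schwarz, we get $\|\nabla H_\tau(x,\cdot)\|_1\leq C\tau^{-1/2}$ for $\tau\leq T$. By the semigroup property this norm is at most $CT^{-1/2}$ for $\tau\geq T$.

Set $M=1+\max Q$. We apply $P_\tau$ to \eqref{eq:bochner}, with $w$ constant, and integrate in $\tau$. For all $x$ and $s\leq1$ we obtain
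\begin{equation}\label{eq:heat}
Q(x)+C^{-1}\int_0^sP_\tau D^2(x)\,d\tau\leq P_sQ(x)+CsM+C\sqrt M\Big(\sqrt s+\frac s{\sqrt T}\Big).
\end{equation}
Let $x$ be a maximum point of $Q$, and set $s_0=\e\min(1,\sqrt{MT})$. If $\e=\e(n,\Lambda)$ is small, \eqref{eq:heat} shows that $P_sQ(x)\geq\frac M2-1$ for all $s\leq s_0$. On the other hand $\Delta(F^2)\geq C^{-1}Q-C$ and $F$ is bounded, so $\int_0^{s_0}P_sQ(x)\,ds\leq C$. Thus $s_0M\leq C$, which implies
$$
M\leq CT^{-1/3}.
$$

For $s\leq T$ and any $x$, \eqref{eq:heat} gives $\int_0^sP_\tau D^2(x)\,d\tau\leq CM$. Since $|\Ric|\leq C(1+D)$, Cauchy--Schwarz yields $k_s\leq C\sqrt{sM}$. In particular $k_T\leq CT^{1/3}$. Either $T=1$ or $k_T=\frac1{16m}$, so $T\geq C^{-1}$. Hence $M\leq C$, and the first assertion follows.

Theorem \ref{thm:kato}.2 now applies. Letting $r\to0$ in it gives $\Vol\,B(x,R)\leq CR^m$ for $R\leq\sqrt T$. By the doubling property and the diameter bound, $X$ is covered by a bounded number of balls of radius $\sqrt T/2$, and all balls of this radius have comparable volumes. These volumes are bounded from below by (iii). Theorem \ref{thm:kato}.2 then gives the lower bound at all smaller radii.
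\end{proof}

\section{A Calder\'on--Zygmund inequality}\label{sec:CZ}

In this section we finish the proof of Theorem A. Constants depend on $n,p,\kappa$. The main step is the following.

\begin{theorem}\label{thm:CZ}
Let $(X,\omega)\in\cM$, and let $\phi$ be a smooth function such that $|\nabla\phi|\leq1$ and $|\Delta\phi|\leq1$. Then
$$
\int_X|dd^c\phi|^p\leq C\,\Vol(X).
$$
\end{theorem}

Harmonic functions on a singular cone can have homogeneity between $1$ and $2$, so we do not try to bound the real Hessian. We study instead the $1$-form $d^c\phi$ modulo exact forms.

\subsection{One-forms on cones}

Let $Z$ be a model cone with link $Y$ and radial function $r$, and set $B_s=\{r<s\}$. The dilations $D_\lambda$ preserve $\cR$. They are generated by $\xi=r\partial_r$, which satisfies $\nabla\xi={\rm Id}$ on $\cR$.

The singular set has vanishing ${\mathcal H}^{m-2}$ measure. On any bounded set there are therefore Lipschitz cut-off functions $0\leq\zeta_j\leq1$, vanishing near $Z\setminus\cR$, such that
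\begin{equation}\label{eq:cutoff}
\zeta_j\to1\ \text{ a.e.}\qquad\text{and}\qquad\int|\nabla\zeta_j|^2\to0 .
\end{equation}
It follows that a bounded subharmonic function on $\cR\cap B_s$ lies in $W^{1,2}_{\rm loc}(B_s)$ and is subharmonic on $B_s$. It thus satisfies the mean value inequality, and it is locally Lipschitz if it is harmonic \cite{Jia14}. As $\cR$ is Ricci-flat, a $1$-form $\gamma$ in the kernel of the Hodge Laplacian satisfies $\Delta|\gamma|^2=|\nabla\gamma|^2$. If $\gamma$ is bounded, \eqref{eq:cutoff} shows that $\nabla\gamma\in L^2_{\rm loc}(B_s)$.

\begin{lem}\label{lem:cone}
Let $\alpha$ be a smooth bounded $1$-form on $\cR\cap B_{1/2}$ with $\nabla\alpha\in L^2$, $d^*\alpha=0$ and $d^*d\alpha=0$. There is a Lipschitz function $h$ on $B_{1/4}$ such that, for all $s\leq\frac14$,
$$
\int_{B_s}|\alpha-dh|^2\leq C(m)\,s^{m+2}\int_{B_{1/2}}|d\alpha|^2 .
$$
\end{lem}

\begin{proof}
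Set $a=\alpha(\xi)$ and $\gamma=\iota_\xi d\alpha={\mathcal L}_\xi\alpha-da$. Since $\nabla\xi={\rm Id}$ and $\alpha$ is harmonic and coclosed, the function $a$ is harmonic. It is bounded, hence locally Lipschitz, and $a(o)=0$.

For $\lambda<1$ close to $1$, the forms $(D_\lambda^*\alpha-\alpha)/(\lambda-1)$ are bounded, harmonic and coclosed. They are uniformly bounded in $L^2$ because ${\mathcal L}_\xi\alpha=\nabla_\xi\alpha+\alpha\in L^2$. By the mean value inequality, ${\mathcal L}_\xi\alpha$ is locally bounded on $B_{1/2}$. Thus $\gamma$ is locally bounded, harmonic and coclosed, and $\nabla\gamma\in L^2_{\rm loc}$.

Consider the vector field $W=\frac12\nabla|\gamma|^2+\nabla_\gamma\gamma\in L^2_{\rm loc}$. Since $\Ric=0$ and $\dv\,\gamma=0$,
$$
\dv\, W=|\nabla\gamma|^2+\nabla_j\gamma_k\nabla_k\gamma_j\geq0 .
$$
Since $\gamma(\xi)=0$, we have $\langle\nabla_\gamma\gamma,\xi\rangle=-|\gamma|^2$, hence
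$$
\langle W,\partial_r\rangle=\tfrac12\partial_r|\gamma|^2-r^{-1}|\gamma|^2 .
$$
We test $\dv\, W\geq0$ against $\zeta_j\chi(r)$, where $\chi\geq0$ is non-increasing with compact support in $[0,\frac12)$, and let $j\to\infty$. This shows that the flux of $W$ through almost every sphere is non-negative. In other words $I(r)=\int_Y|\gamma|^2(r,\cdot)$ satisfies $I'\geq2I/r$. So $I(r)/r^2$ is non-decreasing, and
$$
I(r)\leq Cr^2\int_{B_{1/2}}|d\alpha|^2\qquad\text{for }r\leq\tfrac14 .
$$

The function $h=\int_0^1a\circ D_\lambda\,\frac{d\lambda}\lambda$ is Lipschitz on $B_{1/4}$. We integrate the identity $\lambda\partial_\lambda D_\lambda^*\alpha=D_\lambda^*(\gamma+da)$ and use $|D_\lambda^*\alpha|=O(\lambda)$ to get
$$
\alpha-dh=\int_0^1D_\lambda^*\gamma\,\frac{d\lambda}\lambda .
$$
The $L^2(Y)$ norm of $D_\lambda^*\gamma$ at radius $r$ is $\lambda I(\lambda r)^{1/2}$. The lemma follows from Minkowski's inequality.
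\end{proof}

\subsection{Decay modulo exact forms}

Let $(X,\omega)\in\cM$ and $r\leq1$. Let $\alpha$ be a smooth bounded real $1$-form on $B(x,r)$ such that $d\alpha$ has type $(1,1)$, and set $b=\tr_\omega d\alpha$. By \eqref{eq:HR} and Stokes' theorem,
\begin{equation}\label{eq:maxwell}
d^*d\alpha=d^*(b\,\omega).
\end{equation}
If $\alpha$ is coclosed, this reads $\nabla^*\nabla\alpha+\Ric(\alpha)=d^*(b\,\omega)$. We apply Moser iteration to $(|\alpha|^2+r^2\|b\|_\infty^2)^{1/2}$, using Theorem \ref{thm:Lp}.1 and the $L^p$ bound on $\Ric$. For coclosed $\alpha$ it gives
\begin{equation}\label{eq:moser}
\sup_{B(x,r/2)}|\alpha|^2+r^{2-m}\int_{B(x,r/2)}|\nabla\alpha|^2
\leq C\Big(r^{-m}\int_{B(x,r)}|\alpha|^2+r^2\|b\|_\infty^2\Big).
\end{equation}

For general $\alpha$ we define the \emph{excess}
$$
E(r)=\inf_{h\in W^{1,2}_{\rm loc}(B(x,r))}\Big(r^{-m}\int_{B(x,r)}|\alpha-dh|^2\Big)^{1/2}.
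$$
The infimum is attained by orthogonal projection. The minimizer $\alpha-dh$ is smooth and coclosed, so \eqref{eq:moser} applies to it. Note that $E(\vartheta r)\leq\vartheta^{-m/2}E(r)$ for $\vartheta\leq1$.

We say that the scale $r$ is \emph{$\delta$-conical} at $x$ if $r\leq\delta$ and
$$
\Theta(x,\delta r)-\Theta(x,r/\delta)\leq\delta .
$$

\begin{lem}\label{lem:decay}
There is a constant $C_1$ such that, for each $\vartheta\in(0,\frac18]$, one can find $\delta>0$ with the following property. If $r$ is $\delta$-conical at $x$, then
\begin{align}
E(\vartheta r)&\leq C_1\vartheta E(r)+\delta^{-1}r\|b\|_\infty,\label{eq:dec1}\\
E(\vartheta r)&\leq\tfrac12\vartheta E(r)+\delta^{-1}r\|d\alpha\|_\infty .\label{eq:dec2}
\end{align}
\end{lem}

\begin{proof}
Fix $\vartheta$, and suppose that one of the inequalities fails for a sequence of data with $\delta_i\to0$. We rescale the metrics so that $r=1$. We subtract the minimizing exact form on the unit ball, and normalize so that
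$$
d^*\alpha_i=0,\qquad E_i(1)^2=\int_{B(x_i,1)}|\alpha_i|^2=1 .
$$
As $E_i(\vartheta)\leq\vartheta^{-m/2}$, the failure of the inequality forces $\|b_i\|_\infty\to0$. In the case of \eqref{eq:dec2} it also forces $\|d\alpha_i\|_\infty\to0$.

The rescaled manifolds satisfy $\int|\Ric|^p\to0$, and their volume ratios at $x_i$ are asymptotically independent of the radius. By Theorem \ref{thm:Lp} they subconverge to a model cone. By \eqref{eq:moser}, the forms $\alpha_i$ are bounded in $L^\infty\cap W^{1,2}$ on $B(x_i,\frac12)$, by a constant which does not depend on $\vartheta$. They subconverge on compact subsets of $\cR\cap B_{1/2}$, weakly in $W^{1,2}$ and strongly in $L^2$, to a form $\alpha$ with the same bounds. By \eqref{eq:maxwell} we have $d^*\alpha=0$ and $d^*d\alpha=0$. Thus $\alpha$ is smooth, and Lemma \ref{lem:cone} provides a function $h$.

The function $\zeta_jh$ vanishes near the singular set, so it can be transplanted to the approximating manifolds and used as a competitor for $E_i(\vartheta)$. Since the $\alpha_i$ are uniformly bounded and volumes converge,
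$$
\limsup_{i\to\infty}E_i(\vartheta)^2\leq\vartheta^{-m}\int_{B_\vartheta}|\alpha-d(\zeta_jh)|^2 .
$$
Letting $j\to\infty$ and using \eqref{eq:cutoff}, we obtain
$$
\limsup_{i\to\infty}E_i(\vartheta)^2\leq C(m)\,\vartheta^2\int_{B_{1/2}}|d\alpha|^2\leq C_2^2\vartheta^2,
$$
with $C_2$ independent of $\vartheta$. This is a contradiction in the case of \eqref{eq:dec1} if we take $C_1=C_2+1$. In the case of \eqref{eq:dec2} we have $d\alpha=0$, so $E_i(\vartheta)\to0$, which is again a contradiction.
\end{proof}

\begin{prop}\label{pro:morrey}
Fix $r_0,\sigma\in(0,1]$. Let $\alpha$ be defined on $B(x,r_0)$, with $|\alpha|\leq1$ and $d\alpha$ of type $(1,1)$. Then for all $r\leq r_0$:
\begin{enumerate}
\item if $|\tr_\omega d\alpha|\leq1$, then $E(r)\leq C(r_0,\sigma)\,r^{1-\sigma}$;
\item if $|d\alpha|\leq1$, then $E(r)\leq C(r_0)\,r$.
\end{enumerate}
\end{prop}

\begin{proof}
For (1), choose $\vartheta\leq\frac18$ with $C_1\vartheta^\sigma\leq\frac12$, and let $\delta$ be given by Lemma \ref{lem:decay}. Set $r_j=\vartheta^jr_0$ and $e_j=r_j^{\sigma-1}E(r_j)$. If $r_j$ is $\delta$-conical, \eqref{eq:dec1} gives $e_{j+1}\leq\frac12e_j+C$. In any case $e_{j+1}\leq Ce_j$.

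The function $\Theta(x,\cdot)$ is bounded and monotone, and the intervals $[\delta r_j,r_j/\delta]$ have bounded overlap. So the number of indices $j$ for which $r_j$ is not $\delta$-conical is bounded, independently of $X$ and $x$. Therefore $(e_j)$ is bounded, which proves (1). For (2) we argue in the same way with $\vartheta=\frac18$, $e_j=E(r_j)/r_j$ and \eqref{eq:dec2}.
\end{proof}

\subsection{$L^p$ estimates}

\begin{proof}[Proof of Theorem \ref{thm:CZ}]
Set $\eta=dd^c\phi$. Proposition \ref{pro:morrey}.1, applied to $\alpha=d^c\phi$, and \eqref{eq:moser} show that for every $\sigma>0$,
\begin{equation}\label{eq:morrey}
r^{-m}\int_{B(x,r/2)}|\eta|^2\leq C_\sigma r^{-2\sigma}\qquad(x\in X,\ r\leq1).
\end{equation}

{\it Step 1}. Call a ball $B(x,r)$ \emph{regular} if it carries coordinates in which $\frac12\delta_{jk}\leq g_{jk}\leq2\delta_{jk}$ and $|\partial g_{jk}|\leq r^{-1}$. Let $\rho(x)>0$ be the supremum of the radii $r\leq1$ for which $B(x,r)$ is regular. A ball of smaller radius contained in a regular ball is regular, so $\rho$ is $1$-Lipschitz.

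By \eqref{eq:maxwell}, $(d+d^*)\eta=d^*(b\,\omega)$ with $|b|\leq1$. On a regular ball this is an elliptic system with Lipschitz coefficients. Interior $L^p$ estimates and \eqref{eq:morrey} give
\begin{equation}\label{eq:localLp}
\rho(x)^{-m}\int_{B(x,\rho(x)/4)}|\eta|^p\leq C_\sigma\,\rho(x)^{-\sigma p}.
\end{equation}

{\it Step 2}. There is $c\in(0,1)$ such that every ball $B(x,r)$ with $r\leq1$ contains a regular ball of radius $cr$. Otherwise we could rescale a sequence of counterexamples to $r=1$ and pass to a limit. This would contradict the density of $\cR$ and the $C^1$ convergence in Theorem \ref{thm:Lp}.3.

Set $A(r)=\Vol\{\rho\leq r\}$. For $r\leq\frac12$, choose a maximal $2r$-separated subset $\{x_i\}$ of $\{\rho\leq r\}$. The balls $B(x_i,r)$ are disjoint, and each of them contains a ball of radius $cr/2$ on which $cr/2<\rho\leq2r$. By the volume bounds,
$$
A(cr/2)\leq A(r)\leq C\big(A(2r)-A(cr/2)\big).
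$$
Thus $A(cr/2)\leq\frac C{1+C}A(2r)$. By iteration, $A(r)\leq Cr^\tau\Vol(X)$ for some uniform $\tau>0$.

{\it Step 3}. Choose $\sigma$ with $\sigma p<\tau$, so that $\int_X\rho^{-\sigma p}\leq C\,\Vol(X)$. We integrate \eqref{eq:localLp} in $x$. A point $y$ belongs to $B(x,\rho(x)/4)$ for every $x\in B(y,\rho(y)/8)$, and $\rho(x)\leq2\rho(y)$ for such $x$. By Fubini's theorem the integral of the left-hand side is at least $C^{-1}\int_X|\eta|^p$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Conclusions (1) and (2) are Proposition \ref{pro:kato}. This fixes $\kappa=\kappa(n,\Lambda)$ and bounds $\Vol(X)$. For (3) we may assume that $p>m$ and that $L=\int_X|\Ric|^p$ exceeds $\e_0$. Define $r\in(0,1)$ by $r^{2p-m}L=\e_0$.

The metric $\tilde\omega=r^{-2}\omega$ belongs to $\cM$, and its volume is at most $Cr^{-m}$. With respect to $\tilde\omega$ we have $|\nabla F|\leq Cr$ and $|\Delta F|+|\theta|\leq Cr^2$. Theorem \ref{thm:CZ}, applied to $F/(Cr)$, and \eqref{eq:F} give
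$$
\e_0=\int_X|\Ric(\tilde\omega)|_{\tilde\omega}^p\,d\Vol_{\tilde\omega}\leq Cr^{p-m}.
$$
Hence $r$ is bounded from below, and $L$ is bounded from above.
\end{proof}

\section{Geometric applications}\label{sec:appl}

\subsection{Uniform estimates in families}\label{sec:fam}

We use the setting of the introduction. Constants now depend on $\cX,\beta,p_0,B$, and we often drop the index $t$. The volume of $(X_t,\beta_t)$ does not depend on $t$.

A smooth Hermitian metric on $K_\cX$ induces by adjunction volume forms $\mu_t$ on the smooth parts of the fibers. Their Ricci forms are the restrictions of a fixed smooth form $\theta$ on $\cX$. We choose $\lambda>1$ such that $\pm\theta\leq(\lambda-1)\beta$ over $\overline\D$. For $\omega\in\cK_t$ we write
$$
\omega=\beta_t+dd^c\f,\qquad\omega^n=e^{F+c_t}\mu_t,\qquad u=\tr_\omega\beta,
$$
where $\sup\f=0$, $\int F\omega^n=0$ and $c_t$ is a constant. Then \eqref{eq:F} holds, and $\Delta\f=n-u$.

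Let $G_x$ be the Green's function of $\omega$, normalized as in \cite{GT24}. By \cite[Theorems A, B and 1.9]{GT24}, which are proved fiber by fiber and build on \cite{DGG23}, there is $s>1$ such that
\begin{equation}\label{eq:GT}
|\f|+{\rm diam}(X,\omega)\leq C,\qquad G_x\leq C_0,\qquad\|G_x\|_{L^s}+\|\nabla G_x\|_{L^s}\leq C .
\end{equation}
Set $\cG_x=C_0+1-G_x\geq1$. If $\bar v$ denotes the mean of a smooth function $v$, Green's formula reads
\begin{equation}\label{eq:green}
v(x)=\bar v-\frac1{n\Vol(X)}\int_X\cG_x\,\Delta v .
\end{equation}

Locally $\beta$ is the restriction of a smooth K\"ahler form on an ambient space, and bisectional curvature decreases on complex submanifolds. The bisectional curvature of $\beta_t$ is thus uniformly bounded from above. The Chern--Lu inequality gives
\begin{equation}\label{eq:CL}
\Delta\log u\geq u^{-1}\langle\Ric,\beta\rangle-Cu .
\end{equation}

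\begin{proof}[Proof of Theorem B]
It suffices to bound $F$ and $u$, since $|\theta|_\omega\leq Cu$.

\smallskip

{\it Step 1: $F$ is bounded}. We have $\Delta(\pm F-\lambda\f)\geq-C$. By \eqref{eq:GT} and \eqref{eq:green}, $|F|\leq C$.

\smallskip

{\it Step 2: $u$ is bounded in $L^q$ for every $q<\infty$}. The bounded function $f=F+\lambda\f$ satisfies
$$
\Delta f\leq C-u\qquad\text{and}\qquad\Ric+dd^cf\geq-2\lambda\beta .
$$
Set $\Xi=u\omega-\beta$, so that $0\leq\Xi\leq u\omega$. By \eqref{eq:CL},
$$
\Delta\log u\geq-\Delta f+u^{-1}\langle dd^cf,\Xi\rangle-C_1u .
$$
Fix $q\geq1$, and set $a=q+C_1$ and $v=e^{-af}u$. Then
\begin{equation}\label{eq:logv}
\Delta\log v\geq u-C_q+u^{-1}\langle dd^cf,\Xi\rangle .
\end{equation}
By \eqref{eq:HR}, $\langle dd^cf,\Xi\rangle\omega^n=n(n-1)\,dd^cf\wedge\beta\wedge\omega^{n-2}$, so we can integrate this term by parts. Since $\partial\log(v^q/u)=(q-1)\partial\log v-a\,\partial f$, we get
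\begin{align*}
\int\frac{v^q}u\langle dd^cf,\Xi\rangle
&=\int\frac{v^q}u\Big(a\,\Xi(\partial f,\partial f)-(q-1){\rm Re}\,\Xi(\partial\log v,\partial f)\Big)\\
&\geq-\frac{(q-1)^2}{4a}\int v^q|\partial\log v|^2 .
\end{align*}
On the other hand $\int v^q\Delta\log v=-q\int v^q|\partial\log v|^2$, and $(q-1)^2\leq4aq$. Multiplying \eqref{eq:logv} by $v^q$ and integrating, we find $\int v^qu\leq C_q\int v^q$. As $f$ is bounded, $\int u^{q+1}\leq C_q\int u^q$, and Young's inequality proves the claim.

\smallskip

{\it Step 3: $Q$ is bounded in $L^q$ for every $q<\infty$}. We use Lemma \ref{lem:bochner} with $w=C(1+u)$, and fix $q\geq2$. Integration by parts, with $|\Delta F|\leq CD$ and $|\nabla Q|\leq CD\sqrt Q$, gives
$$
\int Q^{q+1}\leq C\int Q^q|\nabla F|^2=-C\int F\,\dv(Q^q\nabla F)\leq C_q\int Q^qD .
$$
Hence $\int Q^{q+1}\leq C_q\int Q^{q-1}D^2$. Multiplying \eqref{eq:bochner} by $Q^{q-1}$ and integrating,
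$$
\int Q^{q-1}D^2\leq C_q\int Q^{q-1}\big(w^2+wQ+wD\big).
$$
By Young's inequality, $\int Q^{q+1}\leq C_q\int w^{q+1}$, which is bounded by Step 2.

\smallskip

{\it Step 4: $u$ is bounded}. The terms $w(w+Q)$ and $V$ in \eqref{eq:bochner} are now bounded in every $L^q$. We apply \eqref{eq:green} to $Q$ and integrate the divergence term by parts. H\"older's inequality and \eqref{eq:GT} give, for all $x$,
$$
Q(x)+C^{-1}\int\cG_xD^2\leq\bar Q+C\int\cG_x\,w(w+Q)+C\int|\nabla G_x||V|\leq C .
$$
Finally \eqref{eq:CL} implies $\Delta u\geq-D^2-Cu^2$. By \eqref{eq:green} again,
$$
u(x)\leq\bar u+C\int\cG_x(D^2+u^2)\leq C .\qedhere
$$
\end{proof}

\subsection{Gromov--Hausdorff limits}\label{sec:GH}

We now prove Theorem C. Write $X_k=X_{t_k}$ and fix $p=m+1$. By Theorems A and B we may assume that $(X_k,\omega_k)\in\cM$, after multiplying $\beta$ and all the $\omega_k$ by a fixed constant. We pass to a subsequence converging to a compact space $Z$, as in Theorem \ref{thm:Lp}.3.

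Since $\beta\leq\Lambda\omega_k$, the inclusions $X_k\subset(\cX,d_\beta)$ are uniformly Lipschitz. They subconverge to a continuous map
$$
\Phi:Z\to X_0,
$$
which is holomorphic on $\cR$.

\begin{lem}\label{lem:reg}
Along a subsequence, $\omega_k$ converges in $C^1_{\rm loc}(X_0^{\rm reg})$ to a K\"ahler metric $\omega_0$, and the convergence is smooth if the $\omega_k$ are cscK. The set $\Phi^{-1}(X_0^{\rm reg})$ is contained in $\cR$ and dense in $Z$, and $\Phi$ maps it isomorphically onto $(X_0^{\rm reg},\omega_0)$. In particular $\Phi$ is surjective.
\end{lem}

\begin{proof}
Near a point of $X_0^{\rm reg}$ the map $\pi$ is a submersion, and $\mu_t$ is comparable to $\beta_t^n$. The constants $c_{t_k}$ are thus bounded from above by the total volume, and from below because $\beta\leq\Lambda\omega_k$. It follows that $\omega_k$ and $\beta$ are uniformly equivalent near this point.

By Theorem A, the Monge--Amp\`ere equation for $\f_k$ has a uniformly Lipschitz right-hand side there. So $\f_k$ is locally bounded in $C^{2,\gamma}$ for some $\gamma>0$ \cite{Wan12}. Then \eqref{eq:F} bounds $F_k$ in $C^{1,\gamma}$, and Schauder estimates bound $\f_k$ in $C^{3,\gamma}$. If the scalar curvature is constant, the bootstrap continues to all orders.

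This proves the convergence and identifies $\Phi^{-1}(X_0^{\rm reg})$ with $X_0^{\rm reg}$. The complement of this set in the connected manifold $\cR$ is a proper analytic subset, so it is dense.
\end{proof}

It remains to show that $\Phi$ is injective. Suppose that $z_1\neq z_2$ have the same image $x_0$, and choose $z_{i,k}\in X_k$ converging to $z_i$. Fix a small Stein neighborhood ${\mathcal U}$ of $x_0$ in $\cX$, on which $\beta=dd^c\varrho$ with $\varrho$ smooth and bounded. Set
$$
U_k={\mathcal U}\cap X_k,\qquad\psi_k=\varrho+\f_k .
$$
The $U_k$ are Stein manifolds, the $\psi_k$ are uniformly bounded, and $dd^c\psi_k=\omega_k$.

Fix a neighborhood ${\mathcal U}'\Subset{\mathcal U}$ of $x_0$. Since $\beta\leq\Lambda\omega_k$, the set $U_k$ contains the $\omega_k$-balls of a fixed radius centered in ${\mathcal U}'\cap X_k$. The form $d^c\psi_k$ is coclosed, so Caccioppoli's inequality and \eqref{eq:moser} bound $|\nabla\psi_k|$ on smaller balls. We may thus assume that $\psi_k$ converges to a continuous function $\psi$ on $\Phi^{-1}({\mathcal U}')$. Proposition \ref{pro:morrey}.2 shows that the excess of $d^c\psi_k$ at $z_{1,k}$ satisfies
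\begin{equation}\label{eq:gauge}
E(r)\leq Cr\qquad\text{for all small $r$, uniformly in }k .
\end{equation}

For $N>0$ we write $|f|_N=|f|e^{-N\psi_k/2}$. We let $\|\cdot\|_N$ be the corresponding $L^2$ norm on $U_k$, for functions or forms, computed with the metric $N\omega_k$.

\begin{lem}\label{lem:peak}
There exist $N,C>0$ and, for all large $k$, a holomorphic function $f_k$ on $U_k$ such that
$$
\|f_k\|_N\leq C,\qquad|f_k|_N(z_{1,k})\geq\tfrac12,\qquad|f_k|_N(z_{2,k})\leq\tfrac14 .
$$
\end{lem}

\begin{proof}
We first record two estimates, whose constants do not depend on $k$ or on $N\gg1$. All balls in this proof refer to the metric $N\omega_k$.

We have $\Ric+dd^c(N\psi_k+F_k)=N\omega_k+\theta\geq\frac N2\omega_k$, and $F_k$ is bounded. By H\"ormander's theorem \cite{Dem82}, for any compactly supported smooth $s$ there is a holomorphic $f$ on $U_k$ with
\begin{equation}\label{eq:hor}
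\|f-s\|_N\leq C\|\db s\|_N .
\end{equation}
Next let $\nabla$ be the Chern connection of the weight $e^{-N\psi_k}$. For holomorphic $f$, the Bochner formulas of \cite[\S2]{DS14} give, in the metric $N\omega_k$,
$$
\Delta|f|_N^2=|\nabla f|_N^2-n|f|_N^2,\qquad
\Delta|\nabla f|_N\geq-C(1+|\Ric|)|\nabla f|_N .
$$
By Moser iteration,
\begin{equation}\label{eq:lip}
|f|_N+|\nabla f|_N\leq C\|f\|_N\quad\text{on }B(z_{i,k},1).
\end{equation}

Choose $N_j\to\infty$ such that $(Z,\sqrt{N_j}\,d,z_1)$ converges to a tangent cone. Let $C-1$ be the $L^2$ norm of $e^{-r^2/4}$ on this cone. If the lemma fails for this $C$, then for each $j$ it fails with $N=N_j$ for arbitrarily large $k$. We can choose such a $k=k_j$ so large that $(X_k,N_j\omega_k,z_{1,k})$ converges to the same cone, which is thus a model cone. We will construct $f_k$ for large $j$ along a subsequence, a contradiction.

Fix $\e>0$. By \eqref{eq:cutoff}, there are $R>1$ and a smooth function $0\leq\chi\leq1$, compactly supported in $\cR\cap B_R$, such that
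$$
\int\big((1-\chi)^2+|\nabla\chi|^2\big)e^{-r^2/2}\leq\e^2 .
$$
Let $\alpha_j=d^c(N_j\psi_k)-dh_j$ realize the excess on $B(z_{1,k},8R)$. By \eqref{eq:gauge} and \eqref{eq:moser}, the forms $\alpha_j$ are bounded in $L^\infty\cap W^{1,2}$ on $B(z_{1,k},4R)$. A subsequence converges in $L^2_{\rm loc}(\cR\cap B_{4R})$ to a bounded coclosed form $\alpha$. Its differential is the K\"ahler form $dd^c(r^2/2)$ of the cone. Lemma \ref{lem:cone}, rescaled and applied to the closed and coclosed form $\alpha-d^c(r^2/2)$, gives
$$
\alpha=d^c(r^2/2)+dh\qquad\text{on }\cR\cap B_{2R}.
$$

We transplant $\chi$, $r$ and $h$ to $X_k$, and set
$$
s_j=\chi\exp\Big(\tfrac12N_j\psi_k+ih_j-\tfrac14r^2+ih\Big).
$$
Since $\frac12\db(N_j\psi_k)+i\db h_j=-i\alpha_j^{0,1}$, we have
$$
|\db s_j|_{N_j}=e^{-r^2/4}\,\Big|\db\chi+\chi\big(-\tfrac14\db r^2+i\db h-i\alpha_j^{0,1}\big)\Big| .
$$
The term in parentheses tends to $0$ in $L^2$ on the support of $\chi$, because $-i\alpha^{0,1}=\frac14\db r^2-i\db h$. Hence $\|\db s_j\|_{N_j}\leq2\e$ for large $j$.

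Let $f$ be the holomorphic function given by \eqref{eq:hor}. For large $j$, the support of $s_j$ misses $B(z_{2,k},1)$. So $|f|_{N_j}$ is $O(\e)$-close in $L^2$ to the Gaussian $e^{-d(z_{1,k},\cdot)^2/4}$ on $B(z_{1,k},1)$, and to $0$ on $B(z_{2,k},1)$. By \eqref{eq:lip} it is uniformly Lipschitz on these balls, which are non-collapsed. If $\e$ is small enough, $f$ therefore has the three required properties.
\end{proof}

\begin{proof}[Proof of Theorem C]
Fix $N$ as in Lemma \ref{lem:peak}. The functions $f_k$ are bounded in $L^2(U_k)$. By the mean value inequality and \eqref{eq:moser}, applied to $d^c$ of their real and imaginary parts, they are uniformly bounded and locally uniformly Lipschitz on ${\mathcal U}'\cap X_k$. A subsequence converges to a continuous function $f$ on $\Phi^{-1}({\mathcal U}')$.

On $X_0^{\rm reg}\cap{\mathcal U}'$ this limit is holomorphic and bounded. As $X_0$ is normal, it extends to a holomorphic function $\tilde f$ on $X_0\cap{\mathcal U}'$. By the density statement in Lemma \ref{lem:reg}, $f=\tilde f\circ\Phi$. Therefore
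$$
|\tilde f(x_0)|\,e^{-N\psi(z_1)/2}\geq\tfrac12>\tfrac14\geq|\tilde f(x_0)|\,e^{-N\psi(z_2)/2},
$$
which forces $\psi(z_1)<\psi(z_2)$. Exchanging the roles of $z_1$ and $z_2$ gives the opposite inequality, a contradiction. Thus $\Phi$ is a continuous bijection between compact spaces, hence a homeomorphism.

The restriction $\Phi_{|\cR}$ is a holomorphic homeomorphism onto an open subset of a normal space, so it is a biholomorphism onto its image. Together with Lemma \ref{lem:reg}, this shows that $\Phi(\cR)=X_0^{\rm reg}$. Assertions (2) and (3) now follow from Theorem \ref{thm:Lp}.3 and \ref{thm:Lp}.4. Finally the potentials $\f_k$ are uniformly Lipschitz for $\omega_k$, as seen above. Their limit $\f_0$ is continuous on $Z\simeq X_0$, which completes (1).
\end{proof}

\subsection{Smoothable cscK metrics}

Assume in addition that $X_0$ has klt singularities and that the Mabuchi functional of $(X_0,\beta_0)$ is coercive. By \cite[Theorem C]{PTT23}, the class of $\beta_t$ contains a unique cscK metric $\omega_t$ for all small $t\neq0$.

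\begin{coro}\label{cor:csck}
The metrics $\omega_t$ are uniformly non-collapsed, and their Ricci curvature is uniformly bounded in $L^p$ for every $p<\infty$. Every Gromov--Hausdorff limit of $(X_t,\omega_t)$ as $t\to0$ is the completion of a cscK metric on $X_0^{\rm reg}$, and it is homeomorphic to $X_0$.
\end{coro}

\begin{proof}
The densities $\omega_t^n/\beta_t^n$ are bounded in $L^{p_0}$ for some $p_0>1$, by \cite[Theorem 5.3]{PTT23} (see \cite[\S3.2]{GT24}). The scalar curvature equals $n\int_{X_t}\theta\wedge\beta^{n-1}/\int_{X_t}\beta^n$, so it is bounded. Thus $\omega_t\in\cK_t$ for a suitable $B$, and Theorems A, B and C apply.
\end{proof}

\begin{rem}
No ambient family is needed when $\Ric(\omega)$ is cohomologous to a multiple $c\,\omega$. We can then take $\theta=c\,\omega$, with $|c|\leq\sup|S|$, and Green's formula bounds $F$ in terms of $\sup|S|$ and $\sup_{x,y}G_x(y)$. In this case assumption (ii) of Theorem A can be replaced by an upper bound on the Green's function.
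\end{rem}

\end{document}
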